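\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\del}{\partial}
\newcommand{\delb}{\bar\partial}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\id}{\mathrm{id}}
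\newcommand{\PU}{\mathrm{PU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}

\title{Pluripotential Deformations of Complex Hyperbolic Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a cocompact lattice in $\PU(2,1)$ can be deformed to Zariski dense subgroups of a larger simple Lie group. The lattice is the fundamental group of Stover's surface, the larger group is $\SO(4,4)$, and the deformed representations are discrete and faithful. They are obtained from a cohomology class whose square vanishes because of triality.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A cocompact lattice in a simple Lie group $H$ of real rank one, not locally isomorphic to $\mathrm{SL}_2(\RR)$, can be deformed in $H$ only by conjugation \cite{Wei62}. It may still move inside a larger group $G\supset H$. Many real hyperbolic lattices do: bending along a totally geodesic hypersurface turns them into Zariski dense subgroups of $\SO(n+1,1)$ or $\mathrm{SL}_{n+1}(\RR)$ \cite{JM87}. Quaternionic hyperbolic lattices never do \cite{Rag65}, \cite{Cor92}.

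Lattices $\Gamma\subset\PU(n,1)$ with $n\geq 2$ lie between these two cases. There is no real hypersurface to bend along. First order deformations may exist, since Raghunathan's vanishing theorem \cite{Rag65} does not cover the symmetric powers of the standard representation and of its dual. However, they meet a quadratic obstruction. Goldman and Millson \cite{GM87} and Corlette \cite{Cor88} proved that $\Gamma$ is rigid in $\mathrm{SU}(n+1,1)$ up to twisting by a homomorphism to the centralizer. Kim, Klingler and Pansu \cite{KKP12} obtained a quaternionic version, and Klingler \cite{Kli11} extended these results to many other embeddings by Hodge theory. These works leave open whether \emph{some} cocompact lattice of $\PU(n,1)$ can be deformed to a Zariski dense subgroup of \emph{some} larger simple group. To our knowledge, no example was known.

In this paper, we give one. The Killing form of $\mathfrak{su}(2,1)$ has signature $(4,4)$, so the adjoint representation embeds $\PU(2,1)$ in $\SO_0(4,4)$. Stover's surface is the arithmetic ball quotient of Euler number $63$ constructed in \cite{Sto14}. We prove:

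\begin{thmintro}\label{intro:main}
Let $\Gamma\subset\PU(2,1)$ be the fundamental group of Stover's surface. There is a real analytic family of representations
\[
\rho_t\colon\Gamma\to\SO_0(4,4),\qquad t\in\CC,\quad |t|<\varepsilon,
\]
such that $\rho_0$ is the adjoint representation and, for $t\neq0$, the representation $\rho_t$ is Zariski dense, Anosov, discrete and faithful.
\end{thmintro}

The same then holds for all subgroups of finite index of $\Gamma$.

One step of our method has a parallel in pluripotential homotopy theory \cite{Ste25}. In \cite{SG26}, Sopena-Gilboy transfers algebraic structures on a bicomplex along a homotopy $h$ for which $[\del,[\delb,h]]$ is the difference between a projector and the identity. One such homotopy controls both differentials and their sum. A homotopy of this kind exists on the Lie algebra of forms with values in the adjoint bundle of $\rho_0$, whose flat connection splits as $D=D'+D''$. The geometry below only provides a solution of the Maurer--Cartan equation for $D''$. The homotopy, together with a positivity argument, turns it into real flat connections. We show:

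\begin{thmintro}\label{intro:criterion}
Let $\Gamma\subset\PU(2,1)$ be a torsion-free cocompact lattice and let $\PU(2,1)\subset G$ be an embedding of Hodge type with discrete centralizer. Let $\xi\in H^1(\Gamma,\g)$ be a complex class of pure bidegree with $[\xi,\xi]=0$. Then there is a real analytic family $\rho_t\colon\Gamma\to G$, defined for small $t\in\CC$, whose derivative at the inclusion $\rho_0$ is $t\mapsto t\xi+\bar t\bar\xi$.
\end{thmintro}

The fact that the cup square is the only obstruction in this setting is due to Goldman and Millson \cite{GM88}. We give a direct proof of it, in which the flat connection is described by a single potential. The main difficulty is to find a nonzero class $\xi$ as above. For this we use the description of the cup product of Stover's surface by D\v{z}ambi\'c and Roulleau \cite{DR14}, which we interpret in terms of the group $G_2$. Call a plane in the complexified imaginary octonions \emph{null} if the cross product vanishes on it.

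\begin{thmintro}\label{intro:null}
The Albanese map of Stover's surface is an immersion. The tangent space of the Albanese variety can be identified with the complexified imaginary octonions in such a way that all tangent planes of the surface are null.
\end{thmintro}

The tangent planes thus filter a trivial bundle, and $\xi$ is the first extension class of this filtration. Triality places $G_2$ and $\mathrm{PGL}_3$ inside $\SO_8$ with a common Levi subgroup, and this is what allows us to read $\xi$ as a deformation of $\rho_0$. The construction also has global consequences:

\begin{thmintro}\label{intro:components}
Let $\Gamma$ and $\rho_0$ be as in Theorem~\ref{intro:main}.
\begin{enumerate}
\item The connected component of $\rho_0$ in $\Hom(\Gamma,\SO_0(4,4))$ consists of discrete and faithful representations, and contains Zariski dense ones.
\item The connected component of $\rho_0$ in $\Hom(\Gamma,\GL_8(\CC))$ contains the trivial representation.
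\end{enumerate}
\end{thmintro}

The first part combines Theorem~\ref{intro:main} with work of Beyrer and Kassel \cite{BK23}. It gives a higher Teichm\"uller space, with Zariski dense points, for a complex hyperbolic surface. Our examples belong to one commensurability class in $\PU(2,1)$, and we obtain no result for $n\geq3$.

\medskip
The paper is organized as follows. In Section~\ref{sec:transfer} we construct the homotopy and prove Theorem~\ref{intro:criterion}. In Section~\ref{sec:triality} we collect the facts on $G_2$ and triality that we need. Section~\ref{sec:stover} contains the proof of Theorem~\ref{intro:null}. Lastly, in Section~\ref{sec:def} we construct the class $\xi$ and prove Theorems~\ref{intro:main} and~\ref{intro:components}. An analytic lemma is proved in the appendix.

\subsection*{Notation and conventions}
We write $H=\PU(2,1)$. Throughout, $\Gamma\subset H$ is a torsion-free cocompact lattice and $S$ is the quotient of the complex $2$-ball by $\Gamma$. Its holomorphic tangent and cotangent bundles are $T$ and $\Omega$. The canonical class $K_S$ is ample and $c_1^2=3c_2>0$. Lie algebras are complex unless they carry the subscript $\RR$. Brackets of operators are graded commutators. By Borel's density theorem, $\Gamma$ and $H$ have the same invariant subspaces in finite-dimensional representations of $H$.

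\section{Bidifferential Lie algebras and homotopy transfer}\label{sec:transfer}

In this section we attach a bidifferential bigraded Lie algebra to an embedding of $H$ and contract it onto its cohomology. We then use the contraction to integrate cohomology classes to flat connections.

\subsection{The bicomplex of an embedding}
Let $K\cong\mathrm U(2)$ be the stabilizer in $H$ of a point of the ball. There is an element $Z\in\h$ whose eigenspaces give a grading
\[
\h=\h^{-1}\oplus\h^0\oplus\h^1,
\]
where $\h^0$ is the complexified Lie algebra of $K$ and $\h^1$ is the holomorphic tangent space at that point. If $H\subset G$, we denote by $\g^k$ the eigenspace of $\ad Z$ in $\g$ with eigenvalue $k$, and by $(-1)^Z$ the operator equal to $(-1)^k$ on $\g^k$.

\begin{defi}
An embedding of $H$ in a connected linear semisimple group $G$ is \emph{of Hodge type} if $(-1)^Z$ is a Cartan involution of $\g_\RR$.
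\end{defi}

Fix such an embedding, and let $\rho_0\colon\Gamma\to G$ be the inclusion. The flat bundle of $\Ad\rho_0$ is $(\Gamma\backslash H)\times_K\g$. We write $A^{r,s}(\g^k)$ for the forms of type $(r,s)$ with values in the subbundle with fibre $\g^k$. The flat connection is
\[
D=\del+\delb+\ad\phi+\ad\bar\phi,
\]
where $\del+\delb$ is the canonical $K$-connection and $\phi\in A^{1,0}(\h^1)$ is the identity of $T$. Set
\[
\Ll^{p,q}:=\bigoplus_kA^{p+k,\,q-k}(\g^k),\qquad D':=\del+\ad\bar\phi,\qquad D'':=\delb+\ad\phi.
\]
Then $(\Ll,D',D'')$ is a bidifferential bigraded Lie algebra whose total cohomology is $H^*(\Gamma,\g)$. Conjugation with respect to $\g_\RR$ exchanges $D'$ and $D''$.

Let $B$ be the Killing form. The Hodge metric is given by $|v|^2=(-1)^{k+1}B(v,\bar v)$ for $v\in\g^k$. The K\"ahler identities hold for $D'$ and $D''$ (see \cite[Section 2]{Zuc79} and \cite[Section 2]{Sim92}). In particular,
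\[
[D',D''^*]=[D'',D'^*]=0,\qquad \Box:=[D',D'^*]=[D'',D''^*]=\tfrac12[D,D^*],
\]
and $\Box$ commutes with the dual Lefschetz operator $\Lambda$. Let $\Pi$ be the harmonic projector and let $N$ be the Green operator of $\Box$. We identify cohomology with harmonic forms, so that it inherits the bigrading.

\begin{prop}\label{prop:contraction}
The operator $h:=D'^*D''^*N^2$ has bidegree $(-1,-1)$ and satisfies
\[
[D',[D'',h]]=\Pi-\id,\qquad \bar h=-h.
\]
\end{prop}

\begin{proof}
The K\"ahler identities give $[D'',h]=-D'^*N$, and hence $[D',[D'',h]]=-\Box N=\Pi-\id$. Conjugation exchanges the anticommuting operators $D'^*$ and $D''^*$.
\end{proof}

Thus $h$ is a contraction of $\Ll$ onto its cohomology in the sense of \cite[Section 2.3]{SG26}. Put
\[
D^c:=D''-D',\qquad \kappa:=\tfrac12[D^c,h].
\]
Since $[D,[D^c,h]]=2[D',[D'',h]]$, we have
\begin{equation}\label{eq:kappa}
[D,\kappa]=\Pi-\id,\qquad\text{and}\qquad \kappa y=\tfrac12D^chy\quad\text{whenever }D^cy=0.
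\end{equation}

\subsection{Transfer and flat connections}
The following lemma is proved in Appendix~\ref{app}. We denote by $\|\cdot\|$ the Sobolev norm of order $4$.

\begin{lemm}\label{lemm:potential}
For every sufficiently small real harmonic $1$-form $\eta$ there is a smooth section $u=u(\eta)$ of the adjoint bundle such that
\begin{equation}\label{eq:potential}
u=\tfrac14\,h\,[\eta+D^cu,\ \eta+D^cu].
\end{equation}
The form $\alpha(\eta):=\eta+D^cu(\eta)$ is real, depends real analytically on $\eta$ for the norm $\|\cdot\|$, and satisfies $\|\alpha(\eta)-\eta\|=O(\|\eta\|^2)$.
\end{lemm}

\begin{rema}
Iterating \eqref{eq:potential} expands $u$ as a sum over binary trees. The leaves carry $\eta$, the vertices carry the bracket, the internal edges carry $\kappa$, and the root carries $h$. In the notation of \cite{SG26}, $\kappa=\frac12(h_{10}+h_{01})$ and $h=h_{11}$. These are the Lie analogues of the trees which define the $\infty$-morphism of the pluripotential transfer theorem.
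\end{rema}

\begin{prop}\label{prop:flat}
If $\eta$ is small and $\Pi[\eta,\eta]=0$, then the connection $D+\alpha(\eta)$ is flat.
\end{prop}

\begin{proof}
Write $\alpha=\alpha(\eta)$ and $y=\frac12[\alpha,\alpha]$. The operator $D^c$ is a derivation of square zero which kills $\eta$. Therefore $D^c\alpha=0$, $D^cy=0$, and
\[
2y=[\eta,\eta]+D^c\big(2[u,\eta]+[u,D^cu]\big).
\]
It follows that $\Pi y=0$. By \eqref{eq:kappa} and \eqref{eq:potential} we have $\alpha=\eta+\kappa y$. The curvature is then
\[
F=D\alpha+y=D\kappa y+y=-\kappa Dy.
\]
The Jacobi identity gives $[y,\alpha]=0$, so $Dy=[D\alpha,\alpha]=[F,\alpha]$. Hence $F=-\kappa[F,\alpha]$, and $\|F\|\leq C\|\alpha\|\,\|F\|$ with $C$ independent of $\eta$. For small $\eta$ this forces $F=0$.
\end{proof}

The holonomy of this connection is a representation $\rho_\eta\colon\Gamma\to G$. By the variation of constants formula, for each $\gamma\in\Gamma$,
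\begin{equation}\label{eq:holonomy}
\rho_\eta(\gamma)=\exp\big(z_\eta(\gamma)+O(\|\eta\|^2)\big)\,\rho_0(\gamma).
\end{equation}
Here $z_\eta$ is the cocycle obtained by integrating $\eta$ along loops. We normalize the sign of the de Rham isomorphism so that $z_\eta$ represents the class of $\eta$.

\subsection{Classes of pure bidegree}
The next lemma is an infinitesimal form of the argument by which vanishing Chern classes force flatness in \cite{Sim92}.

\begin{lemm}\label{lemm:positivity}
Assume that $H$ has no nonzero invariants in $\g$. Let $\xi\in H^1(\Gamma,\g)$ have pure bidegree and satisfy $[\xi,\xi]=0$. Then $[\xi,\bar\xi]=0$.
\end{lemm}

\begin{proof}
The class $[\xi,\bar\xi]$ is real of bidegree $(1,1)$. Its harmonic representative $\nu$ lies in
\[
A^{2,0}(\g^1)\oplus A^{1,1}(\g^0)\oplus A^{0,2}(\g^{-1}).
\]
The section $\Lambda\nu$ is harmonic, and it vanishes because $H^0(\Gamma,\g)=0$. On a K\"ahler surface, $a\wedge\bar a$ equals $|a|^2\mathrm{vol}$ for $a$ of type $(2,0)$ or $(0,2)$, and $-|a|^2\mathrm{vol}$ for $a$ primitive of type $(1,1)$. These signs agree with those of $B(v,\bar v)$ on $\g^{\pm1}$ and on $\g^0$. Thus
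\[
\int_SB(\nu\wedge\nu)=\int_S|\nu|^2\,\mathrm{vol}.
\]
The left side can be computed in cohomology. By invariance of $B$, it is the pairing of $\xi$ with
\[
[\bar\xi,[\bar\xi,\xi]]=\tfrac12[[\bar\xi,\bar\xi],\xi]=0.
\]
Hence $\nu=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:criterion}]
By Lemma~\ref{lemm:positivity}, the real class $\eta_t=t\xi+\bar t\bar\xi$ satisfies $[\eta_t,\eta_t]=0$ in cohomology for all $t\in\CC$. Proposition~\ref{prop:flat} and \eqref{eq:holonomy} give the family $\rho_t:=\rho_{\eta_t}$.
\end{proof}

\section{Basics on triality}\label{sec:triality}

In this section we recall the geometry of null planes and relate it to the adjoint embedding of $H$. The facts on $G_2$ and triality used without proof can be found in \cite{FH91}, \cite{Hel78} and \cite{LM03}.

\subsection{Null planes}
Let $V$ be the $7$-dimensional representation of the complex group $G_2$, and let $\f$ be the Lie algebra of $G_2$. The space $V$ carries an invariant quadratic form and an invariant cross product $\wedge^2V\to V$. We have $\wedge^2V\cong V\oplus\f$, and $\f$ is the kernel of the cross product.

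Let $Z\in\f$ be the coroot of the highest root. Its eigenspaces have the following dimensions:
\[
\begin{array}{c|ccccc}
k&-2&-1&0&1&2\\\hline
\f^k&1&4&4&4&1\\
V^k&0&2&3&2&0
\end{array}
\]
Let $Q\subset G_2$ be the parabolic subgroup with Lie algebra $\f^0\oplus\f^1\oplus\f^2$. Its Levi factor $L$, with Lie algebra $\f^0$, is isomorphic to $\GL(V^1)$. As representations of $L$,
\[
V^0\cong\End_0(V^1),\qquad V^{-1}\cong(V^1)^*,
\]
where $\End_0$ denotes the traceless endomorphisms. The orthogonal space of $V^1$ is $V^0\oplus V^1$.

A plane $P\subset V$ is \emph{null} if $P\times P=0$. The null planes form a single $G_2$-orbit. It contains $V^1$, whose stabilizer is $Q$. In particular, a null plane $P$ is isotropic, and there is a canonical isomorphism
\begin{equation}\label{eq:middle}
P^\perp/P\cong\End_0(P).
\end{equation}

\subsection{Two automorphisms of order three}
Let $\g=\mathfrak{so}_8$ and $\omega=e^{2\pi i/3}$. Triality is an automorphism $\sigma$ of order three of the compact real form of $\g$. Its eigenspaces are
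\[
\g=\f\oplus V_1\oplus V_2,
\]
where $\sigma$ acts on $V_j$ by $\omega^j$, and $V_1\cong V_2\cong V$ as representations of $\f$. We identify $V_1$ with $V$.

Choose $Z$ so that $iZ$ lies in the compact form, and let $c$ be the conjugation of that form. The map $v\mapsto(-1)^Zc(v)$ defines a real form $\g_\RR$ with Cartan involution $(-1)^Z$. Consider the automorphism
\[
\tau:=\sigma\circ\exp\big(-\tfrac{2\pi i}3\ad Z\big).
\]
It preserves $\g_\RR$, and it acts on $\f^k$ by $\omega^{-k}$ and on $V_j^k$ by $\omega^{j-k}$. Its eigenspaces for $1$, $\omega^{-1}$ and $\omega$ are, respectively,
\begin{align*}
\h&=V_2^{-1}\oplus\f^0\oplus V_1^1,\\
\m_-&=\f^{-2}\oplus V_1^{-1}\oplus V_2^0\oplus\f^1,\\
\m_+&=\f^{-1}\oplus V_1^0\oplus V_2^1\oplus\f^2.
\end{align*}
Conjugation exchanges $\m_-$ and $\m_+$. Write $\m_\RR=(\m_-\oplus\m_+)\cap\g_\RR$. The next proposition justifies the notation $\h$ and $Z$.

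\begin{prop}\label{prop:triality}
The inclusion $\h_\RR\subset\g_\RR$ is isomorphic to the adjoint embedding $\mathfrak{su}(2,1)\subset\mathfrak{so}(4,4)$. The corresponding embedding $H\subset\SO_0(4,4)$ is of Hodge type. The representations $\h_\RR$ and $\m_\RR$ of $H$ are irreducible, of dimensions $8$ and $20$.
\end{prop}

\begin{proof}
The algebra $\h$ is reductive, being fixed by an automorphism of finite order. It has dimension $8$, and it has rank $2$ because the centralizer of $Z$ in $\h$ is $\f^0\cong\mathfrak{gl}_2$. So $\h\cong\mathfrak{sl}_3$. The maximal compact subalgebras of $\h_\RR$ and $\g_\RR$ are their parts of even degree, of dimensions $4$ and $12$. Therefore $\h_\RR\cong\mathfrak{su}(2,1)$ and $\g_\RR\cong\mathfrak{so}(4,4)$.

The invariants of $\f^0$ in $\g$ are the multiples of $Z$, so $\h$ has no nonzero invariants in $\g$. Let $W=\CC^8$ be the complexified standard representation of $\mathfrak{so}(4,4)$, so that $\g\cong\wedge^2W$. A nontrivial self-dual representation of $\mathfrak{sl}_3$ of dimension $8$ is either the adjoint one or $\CC^3\oplus(\CC^3)^*\oplus\CC\oplus\CC$. The exterior square of the second has invariants. Hence $W$ is the adjoint representation of $\h$, and its real structure and quadratic form are the usual ones up to scalars.

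Finally, $\wedge^2\mathfrak{sl}_3=\mathfrak{sl}_3\oplus S^3\CC^3\oplus S^3(\CC^3)^*$. The last two summands are $\m_\pm$. They are non-isomorphic and conjugate, so $\m_\RR$ is irreducible. The embedding is of Hodge type by the construction of $\g_\RR$.
\end{proof}

We identify the subgroup with Lie algebra $\h_\RR$ with $H$ in such a way that $\h^1=V_1^1$ is the holomorphic tangent space of the ball. Inside $\SO(W)$, the Levi factor $L\subset G_2$ is the complexification of $K\subset H$, since both groups are connected with Lie algebra $\f^0$. As $L=\GL(\h^1)$, we obtain the following.

\begin{rema}\label{rema:frames}
The holomorphic principal bundle $(\Gamma\backslash H)\times_KL$ is the frame bundle of $T$. So the adjoint bundle of Section~\ref{sec:transfer}, with its operator $\delb$, is the bundle associated with the frame bundle of $T$ and the representation $\g$ of $L$.
\end{rema}

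\section{Null planes on Stover's surface}\label{sec:stover}

In this section $S$ is Stover's surface. We first show that its tangent planes are generically null. We then exclude degeneracy of the Albanese map, first along curves and then at points.

\subsection{The cohomology of Stover's surface}
We use the following results. Write $U=U_3(3)$ for the simple group of order $6048$. Its maximal subgroups have index $28$, $36$ or $63$, and it has a unique irreducible representation of dimension $7$ with rational character \cite{Atlas}.

\begin{theo}[{\cite{Sto14}, \cite[Theorems 1 and 5]{DR14}}]\label{theo:DR}
The surface $S$ has $c_2=63$ and $\Aut(S)=U\times\ZZ/3$. Moreover:
\begin{enumerate}
\item $H^0(S,\Omega)$ is the irreducible representation of $U$ of dimension $7$ with rational character. A generator of $\ZZ/3$ acts on it by a primitive cube root of unity.
\item $\wedge^2H^0(S,\Omega)$ is the sum of irreducible representations of $U$ of dimensions $7$ and $14$. The first is the kernel of $\wedge^2H^0(S,\Omega)\to H^0(S,K_S)$.
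\item $H^{1,1}(S)$ is the sum of irreducible representations of $U$ of dimensions $1$, $7$ and $27$.
\end{enumerate}
\end{theo}

The proof in \cite{DR14} uses a machine computation of the second lower central quotient of $\Gamma$. Our arguments involve no further computation of this kind.

The group $U$ embeds in $G_2$ and acts irreducibly on $V$ \cite{CW83}. This representation is self-dual, and $U$ has only one self-dual irreducible representation of dimension $7$. So we may identify $H^0(S,\Omega)^*$ with $V$ equivariantly. The differential of the Albanese map becomes a morphism
\[
\iota\colon T\longrightarrow V\otimes\Oo_S.
\]

\begin{lemm}\label{lemm:generic}
The map $\iota$ is generically injective, and $\iota(T_s)$ is a null plane whenever it has dimension two.
\end{lemm}

\begin{proof}
By Theorem~\ref{theo:DR}(2), some product of two holomorphic $1$-forms is nonzero. This gives the first claim. The $7$-dimensional summand of $\wedge^2V^*$ is the image of the transpose of the cross product, and it consists of $2$-forms which vanish identically on $S$. Hence $\iota(v)\times\iota(w)=0$ for all $v,w\in T_s$.
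\end{proof}

\subsection{The Albanese map is an immersion}

\begin{lemm}\label{lemm:divisor}
The map $\iota$ is injective on fibres outside a finite set.
\end{lemm}

\begin{proof}
The degeneracy locus of $\iota$ is the base locus of the image of $\wedge^2H^0(S,\Omega)$ in $H^0(S,K_S)$. Let $\Delta$ be its divisorial part, which is invariant under $\Aut(S)$. The image has dimension $14$, so $K_S-\Delta$ is equivalent to a nonzero effective divisor. Thus
\begin{equation}\label{eq:degree}
K_S\cdot\Delta<K_S^2=189.
\end{equation}

Suppose that $C$ is an irreducible component of $\Delta$, and let $C_1$ be the sum of the $n$ curves in its $U$-orbit. By Theorem~\ref{theo:DR}(3), $C_1$ is numerically equivalent to $aK_S$ for a rational number $a$, and $0<a<1$ by \eqref{eq:degree}. Since $C_1^2=189a^2$ is an integer and $189=3^3\cdot7$, we have $a=\frac13$ or $a=\frac23$.

It follows that $\frac13K_S$ is numerically equivalent to $C_1$ or to $K_S-C_1$, so $3$ divides $K_S\cdot C$. From
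\[
n\,K_S\cdot C=189a\in\{63,126\}
\]
we deduce that $n$ divides $42$. The indices of the maximal subgroups of $U$ then force $n=1$. So $C$ is numerically equivalent to $aK_S$, and in particular it is ample. Three distinct translates of $C$ under $\ZZ/3$ would contradict \eqref{eq:degree}. Hence $C$ is invariant under all of $\Aut(S)$.

The subgroup fixing $C$ pointwise is normal. It is also cyclic, because it acts faithfully on the normal line at a smooth point of $C$. So it is trivial or equal to $\ZZ/3$. In the second case, Theorem~\ref{theo:DR}(1) shows that every holomorphic $1$-form pulls back to zero on the normalization of $C$. The Albanese map would then contract an ample curve, which is impossible for a nonconstant map.

Therefore $\Aut(S)$, of order $18144$, acts faithfully on the normalization of $C$. The genus $g$ of this curve is at least $2$, since $S$ is a ball quotient. By adjunction,
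\[
g\leq1+\tfrac{189}2(a^2+a)\leq106.
\]
The Hurwitz bound gives $18144\leq84\cdot105=8820$, a contradiction. So $\Delta=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:null}]
By Lemma~\ref{lemm:generic}, it remains to show that $\iota$ is injective on every fibre. Identify $V$ with $V^*$ by the quadratic form, and let $E$ be the kernel of the transpose
\[
\iota^*\colon V\otimes\Oo_S\to\Omega.
\]
Null planes are isotropic, so $T\subset E$. By Lemma~\ref{lemm:divisor}, the cokernel of $\iota^*$ has finite length $\ell_1$.

Outside a finite set, $E/T$ is isomorphic to $\End_0(T)$ by \eqref{eq:middle}. It has no subsheaf supported at points: a local section of $E$ which lies in $T$ away from a point lies in $T$, by Hartogs' theorem. So $E/T$ is torsion-free, and it embeds in its double dual $\End_0(T)$ with a cokernel of finite length $\ell_2$.

Additivity of the Chern character now gives
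\begin{align*}
0=\ch_2(V\otimes\Oo_S)&=\ch_2(T)+\ch_2(\End_0T)+\ch_2(\Omega)-\ell_1-\ell_2\\
&=(c_1^2-2c_2)+(c_1^2-4c_2)-\ell_1-\ell_2\\
&=2(c_1^2-3c_2)-\ell_1-\ell_2.
\end{align*}
Since $c_1^2=3c_2$, we get $\ell_1=0$. Thus $\iota^*$ is surjective.
\end{proof}

\section{Deformations of the adjoint representation}\label{sec:def}

In this section $G=\SO_0(4,4)$ and $\rho_0$ is the adjoint representation. We construct a class of square zero and show that the deformations it defines are Zariski dense.

\subsection{A class of square zero}
The following holds for any compact ball quotient surface.

\begin{prop}\label{prop:class}
Suppose that there is an embedding of holomorphic vector bundles $\iota\colon T\to V\otimes\Oo_S$ all of whose image planes are null. Then there is a nonzero class $\xi\in H^1(\Gamma,\m_-)$, of bidegree $(-1,2)$, with $[\xi,\xi]=0$.
\end{prop}

\begin{proof}
The space
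\[
\{(s,g)\in S\times G_2\mid gV^1=\iota(T_s)\}
\]
is a holomorphic reduction of the trivial $G_2$-bundle to $Q$. Its quotient by the unipotent radical of $Q$ is the frame bundle of $T$, through the map $(s,g)\mapsto\iota^{-1}g|_{V^1}$. Since $Q/L$ is contractible, we may choose a smooth reduction to $L$.

For each representation of $G_2$, this reduction identifies the trivial bundle on $S$ with the bundle associated with the frame bundle of $T$. Under this identification, the trivial holomorphic structure is
\begin{equation}\label{eq:beta}
\delb+\beta_1+\beta_2,\qquad\beta_k\in A^{0,1}(\f^k).
\end{equation}
By Remark~\ref{rema:frames}, $\beta_1$ is an element of $\Ll^{-1,2}$ and $\beta_2$ is an element of $\Ll^{-2,3}$. The operator \eqref{eq:beta} has square zero. Separating degrees, we find
\[
\delb\beta_1=0,\qquad\delb\beta_2+\tfrac12[\beta_1,\beta_1]=0.
\]
Moreover $[\phi,\beta_k]=0$ for $k=1,2$, because $[V_1^1,\f^k]\subset V_1^{k+1}=0$. Therefore
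\begin{equation}\label{eq:MC}
D''\beta_1=0,\qquad D''\beta_2+\tfrac12[\beta_1,\beta_1]=0.
\end{equation}

Put $\xi:=\Pi\beta_1$. The operator $D''$ and the Laplacian respect the orthogonal decomposition $\g=\h\oplus\m_-\oplus\m_+$, and $\beta_1$ takes values in $\m_-$. So $\xi$ takes values in $\m_-$, has bidegree $(-1,2)$, and
\[
\beta_1=\xi+D''w
\]
for a section $w$ with values in $\g^1\cap\m_-=\f^1$. By \eqref{eq:MC}, the form $[\xi,\xi]$ is $D''$-exact. Its harmonic part vanishes, so $[\xi,\xi]=0$ in $H^2(\Gamma,\g)$.

Suppose that $\xi=0$. Then $\beta_1=\delb w$. For a local section $v$ of the bundle with fibre $V^0$, the vanishing of $V^k$ for $k\geq2$ gives
\[
(\delb+\beta_1+\beta_2)(v-wv)=\delb v-w\,\delb v.
\]
So $v\mapsto v-wv$ embeds $\End_0(T)$ as a holomorphic subbundle of $V\otimes\Oo_S$. This subbundle has trivial determinant. The corresponding map from $S$ to a Grassmannian is therefore constant, and $\End_0(T)$ is trivial. This contradicts $c_2(\End_0T)=4c_2-c_1^2=c_2>0$.
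\end{proof}

\subsection{Zariski density}
Let $\xi$ be as in Proposition~\ref{prop:class}. By Proposition~\ref{prop:triality}, Theorem~\ref{intro:criterion} applies and gives a family $\rho_t$. Let $z_t$ be the cocycle of $t\xi+\bar t\bar\xi$ in \eqref{eq:holonomy}. It is real linear in $t$ and takes values in $\m_\RR$. For $t\neq0$ it is not a coboundary, because $\xi$ and $\bar\xi$ are nonzero classes of different bidegrees.

\begin{prop}\label{prop:dense}
For small $t\neq0$, the representation $\rho_t$ is Zariski dense.
\end{prop}

\begin{proof}
We first show that $\Ad\rho_t$ is irreducible on $\g_\RR$. Otherwise there are nonzero parameters $t_n\to0$ and proper nonzero subspaces $W_n$ invariant under $\Ad\rho_{t_n}$. A subsequence of the $W_n$ converges to a subspace invariant under $\Ad\rho_0$, that is, to $\h_\RR$ or to $\m_\RR$. Replacing $W_n$ by its orthogonal for the Killing form if necessary, we may assume that the limit is $\h_\RR$. Then $W_n$ is the graph of a map $f_n\in\Hom(\h_\RR,\m_\RR)$, and $f_n\to0$.

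Let $j\colon\m_\RR\to\Hom(\h_\RR,\m_\RR)$ be given by the bracket. By \eqref{eq:holonomy}, the invariance of $W_n$ implies
\begin{equation}\label{eq:graph}
f_n-\gamma\cdot f_n=j\big(z_{t_n}(\gamma)\big)+O\big(|t_n|^2+|t_n|\,|f_n|\big)
\end{equation}
for each $\gamma\in\Gamma$, where $\gamma$ acts through $\rho_0$. The group $\Gamma$ is finitely generated and has no nonzero invariants in $\Hom(\h_\RR,\m_\RR)$. So \eqref{eq:graph}, applied to a generating set, gives $|f_n|=O(|t_n|)$.

After passing to a subsequence, $f_n/|t_n|$ converges and $t_n/|t_n|\to\lambda$ with $|\lambda|=1$. Dividing \eqref{eq:graph} by $|t_n|$, we see that $j\circ z_\lambda$ is a coboundary. The map $j$ is injective and $H$-equivariant, so it has an equivariant left inverse. Hence $z_\lambda$ is a coboundary, a contradiction.

The Lie algebra of the Zariski closure of $\rho_t(\Gamma)$ is invariant under $\Ad\rho_t$. It is nonzero, since for small $t$ some $\rho_t(\gamma)$ still has an eigenvalue of modulus greater than one. So it equals $\g_\RR$.
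\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:main}]
By Theorem~\ref{intro:null}, Proposition~\ref{prop:class} applies to Stover's surface. Theorem~\ref{intro:criterion} and Proposition~\ref{prop:dense} give the family and its Zariski density.

For the remaining properties we use three results of \cite{Lab06} and \cite{GW12}. A proximal representation of a rank one group restricts to a projective Anosov representation of any cocompact lattice. The Anosov property is open. An Anosov representation has discrete image and finite kernel. The adjoint representation of $H$ is proximal, since the highest restricted root space of $\mathfrak{su}(2,1)$ is a line. As $\Gamma$ is torsion-free, $\rho_t$ is Anosov, discrete and faithful for small $t$.
\end{proof}

\subsection{Connected components}

\begin{proof}[Proof of Theorem~\ref{intro:components}]
(1) The representation $\rho_0$ is irreducible and projective Anosov, and the boundary of $\Gamma$ is the sphere $S^3$. By \cite{DGK18}, an irreducible projective Anosov representation into $\mathrm{PO}(4,4)$ of a hyperbolic group with connected boundary is $\mathbb H^{4,3}$-convex cocompact, for one of the two signs of the quadratic form. By \cite{BK23}, for a hyperbolic group of virtual cohomological dimension $p\geq2$, the $\mathbb H^{p,q}$-convex cocompact representations into $\mathrm{PO}(p,q+1)$ form a union of connected components. Such representations have discrete image and finite kernel. We apply this with $p=4$ and $q=3$, and conclude by Theorem~\ref{intro:main}.

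(2) Let $\mathcal W$ be the smooth bundle associated with the frame bundle of $T$ and the representation $W=\CC^8$. With the notation of \eqref{eq:beta}, consider the Higgs bundles
\[
\mathcal W_\lambda:=\big(\mathcal W,\ \delb+\lambda\beta_1+\lambda^2\beta_2,\ \phi\big),\qquad\lambda\in\CC.
\]
This is the Rees degeneration of a filtered Higgs bundle. The member $\mathcal W_0$ is the Higgs bundle of $\rho_0$. The member $\mathcal W_1$ is $(W\otimes\Oo_S,\iota)$, where $\iota$ is viewed as a $1$-form with values in $V_1\subset\mathfrak{so}(W)$.

The gauge transformation $\lambda^Z$ multiplies $\beta_k$ by $\lambda^k$ and $\phi$ by $\lambda$. Hence
\[
\mathcal W_\lambda\cong(W\otimes\Oo_S,\lambda^{-1}\iota)\qquad\text{for }\lambda\neq0.
\]
All these Higgs bundles are semistable with vanishing rational Chern classes, and they tend to the trivial Higgs bundle as $\lambda\to\infty$. The moduli space of such Higgs bundles of rank $8$ is homeomorphic to the $\GL_8(\CC)$-character variety \cite[Theorem 7.18]{Sim94}. So $\rho_0$ and the trivial representation have images in the same connected component of the character variety.

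The connected components of $\Hom(\Gamma,\GL_8(\CC))$ are finitely many disjoint invariant closed sets, so their images in the character variety are closed and disjoint. The two representations therefore lie in the same component.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lemm:potential}}\label{app}

Let $\mathsf H^m$ denote the Sobolev space of order $m$. Since $S$ has real dimension $4$, the bracket is bounded on $\mathsf H^m$ for $m\geq4$, and $\mathsf H^4$ embeds in $C^1$. The operator $h$ maps $\mathsf H^m$ to $\mathsf H^{m+2}$, and $D^c$ maps $\mathsf H^{m+1}$ to $\mathsf H^m$. So
\[
\Phi(\eta,u):=u-\tfrac14\,h\,[\eta+D^cu,\ \eta+D^cu]
\]
is a continuous polynomial map from the product of the space of real harmonic $1$-forms with $\mathsf H^5$, to $\mathsf H^5$. It vanishes at the origin. Its partial derivatives there are zero in $\eta$ and the identity in $u$. By the analytic implicit function theorem, the equation $\Phi(\eta,u)=0$ has a unique small solution $u(\eta)$ for small $\eta$. This solution is real analytic in $\eta$ and of order $O(\|\eta\|^2)$.

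If $u\in\mathsf H^{m+1}$ with $m\geq4$, then \eqref{eq:potential} shows that $u\in\mathsf H^{m+2}$. Hence $u$ is smooth.

Conjugation fixes $\eta$, and it changes the signs of $D^c$ and of $h$ by Proposition~\ref{prop:contraction}. So $-\bar u$ is also a small solution of \eqref{eq:potential}. By uniqueness $\bar u=-u$, and therefore $D^cu$ is real. \qed

\end{document}
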